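\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{ccote}[Theorem]{}

\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbc}{\mathbb{C}}
\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\cali}{\mathcal{I}}

\title{Conjugations and the finiteness problem\\ for real loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Duistermaat discovered that much of the topology of a real locus can be read
off from the ambient Hamiltonian manifold \cite{Du}. This paper asks whether
the ambient manifold determines the real locus itself, at least up to finitely
many possibilities. We first recall the results which suggest that it might.

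A {\it real structure} on a symplectic manifold $(M,\omega)$ is a smooth
involution $\tau$ with $\tau^*\omega=-\omega$. Its fixed point set $M^\tau$,
the {\it real locus}, is Lagrangian. Suppose that a torus $T$ acts on $M$ with
moment map $\Phi$, so that $\imath_{X^\#}\omega=d\langle\Phi,X\rangle$ for
every $X$ in the Lie algebra of $T$. The real structure is {\it compatible}
with the action if $\tau(t\cdot p)=t^{-1}\cdot\tau(p)$.

\begin{Theorem}[\cite{Du}]
Let $M$ be a compact connected Hamiltonian $T$-manifold with a compatible real
structure $\tau$, and suppose that $M^\tau\neq\emptyset$. Then
$\Phi(M^\tau)=\Phi(M)$ and
$$
\dim H^*(M^\tau;\bbz_2)=\dim H^*(M^\tau\cap M^T;\bbz_2)\,.
$$
\end{Theorem}

Biss, Guillemin and Holm refined this to a computation of equivariant
cohomology rings \cite{BGH}. Hausmann, Holm and Puppe isolated the underlying
topological structure, that of a {\it conjugation space} \cite{HHP}, and
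Hausmann and Holm showed that it can be recognized on the edges of the torus
action \cite{HH}. These results all use coefficients in $\bbz_2$, and the
cohomology they compute does not depend on the choice of $\tau$. One is led to
three versions of a finiteness problem. Do only finitely many manifolds occur
as real loci
\begin{enumerate}
\item[(F1)] of compatible real structures on a given compact Hamiltonian
$T$-manifold?
\item[(F2)] of real structures on a given closed symplectic manifold?
\item[(F3)] of anti-holomorphic involutions on the smooth projective varieties
of a given complex deformation class?
\end{enumerate}
The last question is a weak form of the finiteness problem studied by
Degtyarev, Itenberg and Kharlamov \cite{DIK,Kh}, which asks whether a complex
deformation class contains only finitely many real deformation classes.

In real dimension at most $4$, the Smith inequality gives a positive answer to
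all three questions. In higher dimensions there are strong constraints as
well. A symplectic toric manifold has only one compatible real locus
\cite{DJ,CC}; see \cite{BKM} for other real structures on these manifolds. Any
two real loci of a closed symplectic manifold are cobordant \cite{Ki}. By a
theorem of Viterbo and Eliashberg \cite{EGH}, no real locus of a uniruled
manifold of dimension at least $6$ is negatively curved. This contrasts with
the flexibility of smooth involutions: Olbermann proved that every
$\bbz_2$-homology $3$-sphere is the fixed set of an involution of $S^6$
\cite{Ol}. On the algebraic side, Lesieutre \cite{Les} and Dinh and Oguiso
\cite{DO} found projective varieties with infinitely many real forms. These
forms are distinguished by conjugacy classes of automorphisms and not by the
topology of their real loci.

We prove that the answer to all three questions is negative, starting in real
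dimension $6$. The manifold $S^2\times S^2\times S^2$ is a counterexample to
each of them. For a GKM action of a $2$-dimensional torus on this manifold, we
find the complete list of real loci for every product symplectic form. We also
show that the failure of (F2) is not special to rational manifolds. Every real
symplectic $6$-manifold with non-empty real locus has a blow-up whose real loci
have unbounded simplicial volume.

Section~\ref{S.review} collects the known facts that we use, and the results
are stated in Section~\ref{S.results}. Section~\ref{S.preli} introduces the
main tool, a surgery which changes the real structure and leaves the symplectic
manifold as it is. The theorems are proved in Section~\ref{S.proofs}.
Section~\ref{S.remarks} says what remains open.

\medskip
\noindent{\bf NOTE:} Angles take values in $\bbr/\bbz$. We write $N(e)$ for the
oriented circle bundle over $S^1\times S^1$ with Euler number $e$. Thus
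$N(e)\approx N(-e)$ and $H_1(N(e);\bbz)\approx\bbz^2\oplus\bbz/e\bbz$.

\section{A review of real loci}\label{S.review}

Let $X$ be a space with $H^{odd}(X;\bbz_2)=0$, and let $\tau$ be an involution
of $X$, generating a group $C$. The involution is a {\it conjugation} if there
are an additive isomorphism
$\kappa\colon H^{2*}(X;\bbz_2)\to H^*(X^\tau;\bbz_2)$ and an additive section
$\sigma$ of $H^*_C(X;\bbz_2)\to H^*(X;\bbz_2)$ with the following property.
For $a$ of degree $2m$, the restriction of $\sigma(a)$ to
$H^*_C(X^\tau;\bbz_2)=H^*(X^\tau;\bbz_2)[u]$ is $\kappa(a)u^m$ plus terms of
lower degree in $u$. In this case $\kappa$ respects products \cite{HHP} and
Steenrod squares \cite{FP}. Recent examples from real algebraic geometry may be
found in \cite{KR}.

\begin{Theorem}[{\cite[Theorem~8.3]{HHP}}]\label{T.HHP}
A compatible real structure on a compact Hamiltonian $T$-manifold $M$ is a
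conjugation if its restriction to $M^T$ is one. This is the case when $M^T$ is
finite and fixed pointwise.
\end{Theorem}

The {\it $1$-skeleton} of a $T$-action is the union of the orbits of dimension
at most $1$. The closures of the components of the union of the
$1$-dimensional orbits are the {\it edges}. The action is {\it GKM} if it has
finitely many fixed points and its edges are $2$-spheres. We put
$T_2=\{t\in T\mid t^2=1\}$. This group acts on the real locus of any compatible
real structure.

We shall use three standard facts.
\begin{enumerate}
\item[(a)] A compatible real structure on a connected manifold satisfies
$\Phi\circ\tau=\Phi$. Indeed, the difference is constant, and $\tau^2={\rm id}$.
\item[(b)] The Darboux theorem, the symplectic neighbourhood theorem and the
local normal form for Hamiltonian actions hold in the presence of a
(compatible) real structure. In the local models, $\tau$ is complex
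conjugation. See \cite{Du,OS}.
\item[(c)] Let $Y$ be a closed $\tau$-invariant symplectic submanifold. A small
symplectic blow-up along $Y$ is a symplectic cut \cite{Ler} performed in a
tubular neighbourhood of $Y$. By (b), it inherits a real structure, whose real
locus is the real blow-up of $M^\tau$ along $Y^\tau$. The construction only
involves the restriction of $\tau$ to this neighbourhood.
\end{enumerate}

\section{Manifolds with infinitely many real loci}\label{S.results}

Let $S^2_a$ be the round sphere of area $a$, with the circle acting by rotation
about the polar axis. We consider
$$
M_{a,b,c}=S^2_a\times S^2_b\times S^2_c\,,\qquad
T=\{(t_1,t_2,t_3)\in (S^1)^3\mid t_1t_2t_3=1\}\,.
$$
The action of $T$ is Hamiltonian and GKM, and it is free outside its
$1$-skeleton. As $T$ is symmetric in the three factors, we may assume that
$a\geq b\geq c$.

\begin{Theorem}[Main Theorem]\label{T.main}
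Let $a\geq b\geq c>0$. Every compatible real structure on $M_{a,b,c}$ is a
conjugation. Up to diffeomorphism, the real loci of these structures are
\begin{enumerate}
\item[(a)] exactly the manifolds $N(4w)$, $w=0,1,2,\dots$, if $b>c$;
\item[(b)] only the $3$-torus, if $b=c$.
\end{enumerate}
In Case (a), for $w$ even, $N(4w)$ is the real locus of a compatible real
structure which agrees with complex conjugation near the $1$-skeleton.
\end{Theorem}

Thus one may fix the symplectic manifold, the torus action and the involution
near the edges, and still leave infinitely many choices for
$H_1(M^\tau;\bbz)$. Moreover, $\dim H^1(M^\tau;k)$ is undetermined for every
field $k$ of characteristic other than $2$. The next corollary settles (F1) for
all dimensions and all tori.

\begin{Corollary}\label{C.range}
Let $0\leq r\leq n$. The following conditions are equivalent.
\begin{enumerate}
\item[(i)] On each compact connected $2n$-manifold with an effective
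Hamiltonian action of an $r$-dimensional torus, the compatible real structures
have finitely many real loci up to homeomorphism.
\item[(ii)] $n\leq 2$ or $r=n$.
\end{enumerate}
When (ii) fails, there is an example with infinitely many compatible real
structures which are conjugations and whose real loci have pairwise
non-isomorphic first homology groups. The action may be taken to have isolated
fixed points if $r\geq1$, and to be GKM if $r\geq2$.
\end{Corollary}

Our construction is local, so it also applies when there is no global torus
action.

\begin{Theorem}\label{T.product}
Let $B$ be a closed symplectic $4$-manifold with a real structure, and let
$\Sigma$ be an orientable component of its real locus. For all sufficiently
small $c>0$, the following holds. For every $k\in\bbz$, there is a real
structure on $B\times S^2_c$ whose real locus has as a component the oriented
circle bundle over $\Sigma$ with Euler number $8k$. In particular, for small
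$c$, all the lens spaces $L(8k,1)$ are real loci of $M_{1,1,c}$.
\end{Theorem}

\begin{Theorem}\label{T.blowup}
Let $M$ be a closed symplectic $6$-manifold with a real structure whose real
locus is non-empty. By blowing up a point and then three disjoint symplectic
spheres, one obtains a symplectic manifold $\widetilde M$ which carries real
structures whose real loci have arbitrarily large simplicial volume.
\end{Theorem}

Finally, we answer (F3).

\begin{Theorem}\label{T.alg}
Let $k\geq1$, and let $N$ be either $N(4k)$ or the lens space $L(4k,1)$. There
is a smooth projective family $(X_t)_{t\in\bbc}$ with
$X_t\approx(\bbc P^1)^3$ for $t\neq0$, such that $X_0$ has an anti-holomorphic
involution with fixed set $N$.

Consequently, for each $n\geq3$, the deformation class of $(\bbc P^1)^n$
contains real projective varieties with infinitely many homotopy types of real
loci. In particular, it contains infinitely many real deformation classes.
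\end{Theorem}

\section{Preliminaries}\label{S.preli}

\begin{ccote}{\it Real points of orbits.}
Let $\tau$ be an involution compatible with an action of a torus $T$.

\begin{Lemma}\label{L.orbit}
If $\tau$ preserves an orbit with connected stabilizer, then the $\tau$-fixed
points of this orbit form exactly one $T_2$-orbit.
\end{Lemma}

\begin{proof}
Write $\tau(p)=t_0\cdot p$. The point $t\cdot p$ is fixed if and only if
$t^2\in t_0T_p$, and such elements $t$ exist. The ratio $s$ of two of them
satisfies $s^2\in T_p$. Since $T_p$ is a torus, this gives $s\in T_2T_p$.
\end{proof}
\end{ccote}

\begin{ccote}\label{gauge}{\it Gauge transformations.}
From here on, $T$ is $2$-dimensional and we identify its Lie algebra with
$\bbr^2$. Let $G$ be a compact Lie group. Let $(U,\omega)$ be a Hamiltonian
$T\times G$-manifold, not necessarily compact, with equivariant moment map
$(\Phi,\mu)$. Then $\Phi$ is $T\times G$-invariant and $\mu$ is $T$-invariant.
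Let $Q\subset\bbr^2$ be an open set and $h\colon Q\to G$ a smooth map. For
$p\in\Phi^{-1}(Q)$, set
\begin{equation}\label{E.hat}
\beta_j(p)=\big\langle\mu(p),(h^{-1}\partial_jh)(\Phi(p))\big\rangle\,,\qquad
\hat h(p)=\exp(\beta(p))\,h(\Phi(p))\cdot p\,,
\end{equation}
where $\beta=(\beta_1,\beta_2)$. This is the gauge action familiar from minimal
coupling \cite{We}, with the $T$-orbits in the role of cotangent fibres. It is
essential for us that $h$ need not have small derivatives.

\begin{Lemma}\label{L.gauge}
The map $\hat h$ is a $T$-equivariant symplectomorphism of $\Phi^{-1}(Q)$ which
preserves $\Phi$.
\end{Lemma}

\begin{proof}
The maps $p\mapsto\exp(\beta(p))\cdot p$ and $p\mapsto h(\Phi(p))\cdot p$ are
$T$-equivariant and preserve $\Phi$. They are inverted by using $-\beta$ and
$h^{-1}$, and $\hat h$ is their composition.

Suppose that a compact group $K$ acts with equivariant moment map $\nu$. Let
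$\gamma$ be a $K$-valued function, let $F(p)=\gamma(p)\cdot p$ and put
$\xi=\gamma^{-1}d\gamma$. Then $dF(v)=\gamma_*(v+\xi(v)^\#)$, so that
$$
F^*\omega(v,v')=\omega(v,v')+\langle d\nu(v'),\xi(v)\rangle
-\langle d\nu(v),\xi(v')\rangle+\langle\nu,[\xi(v),\xi(v')]\rangle\,.
$$
By the Maurer--Cartan equation, this says that
$F^*\omega=\omega-d\langle\nu,\xi\rangle$. For $K=T\times G$ and $F=\hat h$, we
have
$$
\langle\nu,\xi\rangle=\sum_j\Phi_j\,d\beta_j+\sum_j\beta_j\,d\Phi_j
=d\langle\Phi,\beta\rangle\,.
$$
Therefore $\hat h^*\omega=\omega$.
\end{proof}
\end{ccote}

\begin{ccote}\label{twist}{\it Twisting a real structure.}
Let $M$ be a symplectic manifold with a real structure $\tau$, and let
$L=M^\tau$. A {\it twisting region} is a $\tau$-invariant open set
$U\subset M$, together with a Hamiltonian $T\times G$-action on $U$ and a
homomorphism $\rho\colon\bbr/\bbz\to G$, such that
\begin{enumerate}
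\item[(i)] $\Phi$ is a proper map from $U$ to an open set $Q\subset\bbr^2$;
\item[(ii)] $\tau$ is compatible with $T$ and preserves $\Phi$;
\item[(iii)] the circle $\rho$ commutes with $\tau$, and its Hamiltonian
$\mu_\rho=\langle\mu,\rho'(0)\rangle$ satisfies $\mu_\rho\circ\tau=-\mu_\rho$.
\end{enumerate}
Choose a small open disc $D\subset Q$ with centre $q_0$. Let $\vartheta$ be the
polar angle about $q_0$, and put $Z=\Phi^{-1}(q_0)$. Let $w\in\bbz$, and let
$h\colon Q-\{q_0\}\to G$ be a smooth map equal to $\rho(w\vartheta)$ on
$D-\{q_0\}$.

\begin{Proposition}\label{P.twist}
Suppose that $\hat h$ extends to a symplectomorphism $\psi$ of $M-Z$. Then
$\psi\tau\psi^{-1}$ extends to a real structure $\tau'$ on $M$, equal to $\tau$
on $\Phi^{-1}(D)$. The real locus of $\tau'$ is obtained by gluing $L-Z$ to
$L\cap\Phi^{-1}(D)$ by the map
\begin{equation}\label{E.glue}
p\longmapsto\rho\big(w\,\vartheta(\Phi(p))\big)\cdot p\,,
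\qquad p\in L\cap\Phi^{-1}(D-\{q_0\})\,.
\end{equation}
\end{Proposition}

\begin{proof}
Over $D-\{q_0\}$, we have $\beta_j=w\,(\partial_j\vartheta\circ\Phi)\,\mu_\rho$.
Hence $\beta\circ\tau=-\beta$ there, and
$$
\tau(\hat h(p))=\exp(-\beta(p))\,h(\Phi(p))\cdot\tau(p)=\hat h(\tau(p))\,.
$$
So $\psi\tau\psi^{-1}=\tau$ on $\Phi^{-1}(D)-Z$, which proves the first
assertion. The real locus of $\tau'$ is the union of $\psi(L-Z)$ and
$L\cap\Phi^{-1}(D)$. As $\beta$ vanishes on $L\cap\Phi^{-1}(D-\{q_0\})$, the
restriction of $\psi$ to this set is \eqref{E.glue}.
\end{proof}

We call $\tau'$ a {\it $w$-twist} of $\tau$. If the loop $s\mapsto\rho(ws)$ is
contractible in $G$, we can take $h=1$ outside a compact subset of $Q$ and
extend $\hat h$ by the identity. Then $\tau'=\tau$ outside a compact subset of
$U$, and we say that the twist is {\it compactly supported}.

In our applications, $L\cap\Phi^{-1}(D)$ is a disjoint union of solid tori
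$D\times S^1$, on which $\Phi$ is the first projection and $\rho$ is the
standard rotation of the second factor. Formula \eqref{E.glue} then says that
the new real locus is obtained from $L$ by Dehn surgery on the core of each
solid torus. The surgery coefficient is $-1/w$, relative to the product framing
and the product orientation. The operation resembles the coisotropic Luttinger
surgery of \cite{BK}. Here the regluing does not change $(M,\omega)$, because
the gluing map extends over the complement. It may change the real structure,
because the extension does not commute with $\tau$.
\end{ccote}

\section{Proof of the main results}\label{S.proofs}

We start with Theorem~\ref{T.main}, and write $M=M_{a,b,c}$. Let
$(x_j,\theta_j)$ be action-angle coordinates on the three spheres, so that
$(x_1,x_2,x_3)$ ranges over the box $[0,a]\times[0,b]\times[0,c]$. Then
$$
\omega=\sum_j d\theta_j\wedge dx_j\,,\qquad
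\Phi=(q_1,q_2)=(x_1-x_3,\;x_2-x_3)\,.
$$
Complex conjugation $\tau_0$ changes the sign of each $\theta_j$. Its real locus
is $L_0=C_1\times C_2\times C_3$, where $C_j$ is the great circle
$\theta_j\in\{0,\frac12\}$ through the poles.

\begin{ccote}\label{constr}
{\it Construction of the real structures $\tau_w$ when $b>c$.}
Let $R=(0,a-c)\times(0,b-c)$ and $U=\Phi^{-1}(R)$. On $U$ we have $0<x_1<a$ and
$0<x_2<b$. Hence $\theta_1$ and $\theta_2$ are well defined there, and $U$ is
disjoint from the $1$-skeleton. For $p=(p_1,p_2,p_3)\in U$, let $y\in S^2_c$ be
the point $p_3$ rotated through the angle $\theta_1+\theta_2$. Since
$$
\omega=d\theta_1\wedge dq_1+d\theta_2\wedge dq_2
+d(\theta_1+\theta_2+\theta_3)\wedge dx_3\,,
$$
the map $p\mapsto(\Phi(p),(\theta_1,\theta_2),y)$ is a symplectomorphism
\begin{equation}\label{E.prod}
U\approx R\times T\times S^2_c\,.
\end{equation}
This is the product structure along a symmetric probe, in the sense of
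\cite{ABM,Br}. In these coordinates, $T$ acts by translation on the middle
factor, and $\tau_0$ inverts the middle factor and reflects $S^2_c$ in $C_3$.

Let $G=SO(3)$ act on the last factor of \eqref{E.prod}. Let $\rho$ be the group
of rotations about the axis $A_0$ perpendicular to the plane of $C_3$. Its
Hamiltonian is a multiple of the height along $A_0$, so $U$ is a twisting
region. Choose $q_0\in R$ and $r_1>0$ such that the closed disc of radius $r_1$
about $q_0$ lies in $R$. Choose also a smooth path of oriented axes $A_r$, equal
to $A_0$ for small $r$ and to the polar axis for $r\geq r_1$. For $w\in\bbz$,
define $h\colon\bbr^2-\{q_0\}\to SO(3)$ by
$$
h(q)=\hbox{the rotation about $A_{|q-q_0|}$ through the angle }
w\,\vartheta(q)\,.
$$

The rotations about the polar axis act on $U$ by changing $\theta_3$ only. This
circle action is defined on the whole of $M$, with Hamiltonian $x_3-c/2$. So
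Lemma~\ref{L.gauge}, applied to this circle, defines $\hat h$ on the set
$|\Phi-q_0|>r_1$. Applied to $SO(3)$, it defines $\hat h$ on $U-Z$. The two
definitions agree on the overlap and give a $T$-equivariant symplectomorphism
$\psi$ of $M-Z$ which preserves $\Phi$. Let $\tau_w$ be the $w$-twist of
$\tau_0$ given by Proposition~\ref{P.twist}. It is compatible with $T$, since
$\psi$ is equivariant.

If $w$ is even, the loop $s\mapsto\rho(ws)$ is contractible in $SO(3)$. We then
also have a compactly supported $w$-twist. It is compatible with $T$ and agrees
with $\tau_0$ near the $1$-skeleton.
\end{ccote}

\begin{ccote}\label{euler}
{\it The real locus of these twists is $N(4w)$.}
In the coordinates \eqref{E.prod}, we have $L_0\cap U=R\times T_2\times C_3$.
So the surgery takes place in four solid tori. The one with
$\theta_1=\theta_2=0$ is embedded in $L_0$ by
$$
(q,y)\longmapsto\big(x_1=q_1+x_3(y),\ x_2=q_2+x_3(y),\ p_3=y\big)\,.
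$$
Replacing $x_3(y)$ by $s\,x_3(y)$, with $s\in[0,1]$, gives an isotopy to a
product neighbourhood of a fibre of the projection $L_0\to C_1\times C_2$. This
isotopy stays in the open part of $L_0$ where $\theta_1=\theta_2=0$. The other
three solid tori, and their isotopies, are obtained by applying $T_2$.

A surgery with coefficient $-1/w$ on a fibre of an oriented circle bundle
produces another such bundle. The Euler number changes by $w$ or by $-w$,
according to whether the product orientation of the solid torus agrees with the
orientation of the total space. Now each non-trivial element of $T_2$ reflects
two of the circles $C_j$, and therefore preserves the orientation of $L_0$. So
the four contributions have the same sign, and the result is $N(4w)$.
\end{ccote}

It remains to show that no other real locus occurs. In the next three steps,
$\tau$ is any compatible real structure on $M$, with real locus $L$, and we
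allow $b=c$.

\begin{ccote}\label{graph}
{\it The real structure on the $1$-skeleton.}
The edges of the action correspond to the twelve edges of the box. The six
which avoid the vertices $(0,0,0)$ and $(a,b,c)$ map onto the boundary of the
hexagon $\Delta=\Phi(M)$. The preimage of each point of $\partial\Delta$ is a
single orbit. The other six edges form two tripods. Let $Y_0$ and $Y_1$ be the
parts of their images which lie in the interior $\Delta^\circ$. Then $Y_0$ has
centre $(0,0)$ and legs in the directions $(1,0)$, $(0,1)$, $(-1,-1)$, while
$Y_1$ has centre $(a-c,b-c)$ and legs in the opposite directions. Hence
\begin{equation}\label{E.cross}
Y_0\cap Y_1=
\begin{cases}
\{(a-c,0),\,(0,b-c)\} & \hbox{if } b>c\,,\\
[0,a-c]\times\{0\} & \hbox{if } b=c\,.
\end{cases}
\end{equation}

The involution $\tau$ permutes the edges and preserves $\Phi$. As distinct
edges have distinct images, it preserves each edge and each orbit in it. In
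particular it fixes $M^T$ pointwise, so it is a conjugation by
Theorem~\ref{T.HHP}.

Put $P=L/T_2$, and let $\Gamma\subset P$ be the image of the real points of the
$1$-skeleton. All stabilizers in $T$ are connected. By Lemma~\ref{L.orbit}, $P$
is the fixed set of $\tau$ in $M/T$, and $\Gamma$ is the edge graph of the box.
\end{ccote}

\begin{ccote}\label{bundle}
{\it The map $\Phi\colon P\to\Delta$ is a circle bundle over $\Delta^\circ$.}
Let $p\in L$ lie over $\Delta^\circ$, and let $d$ be the dimension of its
stabilizer. The stabilizer acts on the symplectic slice $\bbc^{d+1}$ as the
diagonal torus of $SU(d+1)$. By the local normal form, $L$ has coordinates
$(y_0,\dots,y_d,u)\in\bbr^{d+1}\times\bbr^{2-d}$ near $p$ in which, up to an
affine change in the target,
$$
\Phi=(y_1^2-y_0^2,\dots,y_d^2-y_0^2,\,u)\,.
$$
The stabilizer of $p$ in $T_2$ acts by changing an even number of signs of the
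$y_i$. The differences $y_i^2-y_0^2$ and the product $y_0\cdots y_d$ take
arbitrary values, and they determine $y$ up to such sign changes. Therefore
$(\Phi,y_0\cdots y_d)$ is a chart for $P$ with values in $\bbr^2\times\bbr$.
(This is a real version of the charts of \cite{KT}.)

So $\Phi$ is a proper topological submersion over $\Delta^\circ$, and hence a
fibre bundle \cite[Essay~II, \S1]{KS}. The fibre is not empty, since $\Gamma$
has points over $\Delta^\circ$. Over a regular value, the reduced space is a
closed connected surface with an effective Hamiltonian action of the circle
$(S^1)^3/T$, so it is a sphere. The fibre is the fixed set of an
orientation-reversing involution of this sphere, so it is a circle.
\end{ccote}

\begin{ccote}\label{invariant}
{\it The real locus is determined by one integer.}
The two tripods of $\Gamma$ are sections of this bundle over $Y_0$ and $Y_1$.
These sets are contractible and closed in $\Delta^\circ$. After orienting the
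fibres, we may thus choose an oriented trivialization
$\Delta^\circ\times\bbr/\bbz$ in which the first tripod is the zero section
over $Y_0$. The second one is the graph, modulo $\bbz$, of a continuous
function $f\colon Y_1\to\bbr$.

The tripods are disjoint, so $f$ takes no integer value on $Y_0\cap Y_1$. We
normalize $f$ by requiring $0<f(a-c,0)<1$, and we define
$$
\ell(\tau)=\lfloor f(0,b-c)\rfloor\,.
$$
By \eqref{E.cross}, this integer determines $\lfloor f\rfloor$ on the whole of
$Y_0\cap Y_1$, and it is zero if $b=c$.

Let $\tau'$ be a second compatible real structure, with data $L'$, $P'$,
$\Gamma'$, $f'$, and suppose that $\ell(\tau')=\ell(\tau)$. We claim that
$L'\approx L$. Consider the increasing homeomorphisms of $\bbr$ which commute
with integer translations. We look for a continuous family
$(\varphi_q)_{q\in\Delta^\circ}$ of these, with
$$
\varphi_q(0)=0\ \hbox{ for }q\in Y_0\,,\qquad
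\varphi_q(f(q))=f'(q)\ \hbox{ for }q\in Y_1\,.
$$
Extend $f$ and $f'$ continuously to $\Delta^\circ$. Near a point of
$Y_0\cap Y_1$, both take values in the same interval $(m,m+1)$. There we use the
piecewise linear map which fixes $\bbz$ and sends $f(q)$ to $f'(q)$. Outside
$Y_0$ we use the translation by $f'(q)-f(q)$, and outside $Y_1$ the identity.
All the conditions are convex, so a partition of unity gives a global family.

This family is a fibrewise homeomorphism over $\Delta^\circ$. The spaces $P$
and $P'$ are compact and have one-point fibres over $\partial\Delta$. So it
extends to a homeomorphism $(P,\Gamma)\to(P',\Gamma')$, which matches
corresponding edges. For the same reason, $P$ is obtained from
$\Delta\times S^1$ by collapsing the circles over $\partial\Delta$, so
$P\approx S^3$.

The map $L\to P$ is a $T_2$-covering branched along $\Gamma$. This graph is
tame, being the singular set of a smooth orbifold. The group
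$H_1(P-\Gamma;\bbz)$ is generated by meridians, and the monodromy around an
edge is the element of order two in the stabilizer of that edge. The same holds
for $L'\to P'$. Hence the homeomorphism lifts to the unbranched coverings, and
then to their completions $L$ and $L'$ \cite{Fo}. Homeomorphic $3$-manifolds
are diffeomorphic, so the claim is proved. Taking $\tau'=\tau_0$, we obtain
Part~(b) of the theorem.

Suppose now that $b>c$. Two sides of the rectangle $R$ lie in $Y_0$ and the
other two in $Y_1$. Over each of the two corners in $Y_0\cap Y_1$, join the
first tripod to the second by the positively oriented arc in the fibre. We get
a loop in $P$ lying over $\partial R$. Its winding number in the fibre
direction, for a trivialization over the closure of $R$, is $\ell(\tau)$.

The map $\psi$ of \ref{constr} identifies the circle bundles of $\tau_0$ and
$\tau_w$ away from $q_0$. We use it to transport the orientation of the fibres;
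it then carries one loop to the other. Near $q_0$, both bundles are
$D\times C_3$, and by \eqref{E.glue} the identification is the rotation through
the angle $w\vartheta$. Hence $\ell(\tau_w)=\ell(\tau_0)\pm w$, with a sign
independent of $w$. It follows that $\ell(\tau)=\ell(\tau_w)$ for some
$w\in\bbz$, and then $L\approx N(4w)$ by the claim and \ref{euler}.
\end{ccote}

\noindent This finishes the proof of Theorem~\ref{T.main}. \qed

\paragraph{Proof of Corollary~\ref{C.range}.}
If $n\leq2$, the Smith inequality bounds $\dim H^*(M^\tau;\bbz_2)$, and this
leaves finitely many closed $n$-manifolds. If $r=n$, the levels of $\Phi$ are
single orbits with connected stabilizers. By Lemma~\ref{L.orbit} and the local
normal form, $M^\tau$ is a small cover of the moment polytope. Its
characteristic function is the reduction modulo $2$ of that of $M$, and this
determines $M^\tau$ up to homeomorphism \cite[Proposition~1.8]{DJ}.

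If $n\geq3$, consider $M_{2,2,1}\times(S^2)^{n-3}$. It has an effective GKM
action of the torus $T\times(S^1)^{n-3}$, of dimension $n-1$. The products of
$\tau_w$ with complex conjugation are compatible real structures, with real
loci $N(4w)\times(S^1)^{n-3}$. They are conjugations by Theorem~\ref{T.HHP}.
For $r<n-1$, we restrict the action to a generic subtorus of dimension $r$. The
weights at each fixed point remain non-zero if $r\geq1$, and pairwise
independent if $r\geq2$. \qed

\paragraph{Proof of Theorem~\ref{T.product}.}
Choose a real Darboux chart $\{x_1<a,\ x_2<a\}\subset\bbc^2$ centred at a point
of $\Sigma$, where $x_j=\pi|z_j|^2$. For any $c<a$, the manifold
$B\times S^2_c$ contains the twisting region $U$ of \ref{constr}, with $b=a$.
Perform a compactly supported $2k$-twist of the product real structure. The
argument of \ref{euler} takes place inside the chart. It shows that the
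component $\Sigma\times C_3$ is replaced by the circle bundle with Euler number
$\pm8k$. For the last assertion, take $B=S^2_1\times S^2_1$ with the real
structure $(p,p')\mapsto(\bar p',\bar p)$, whose real locus is a sphere. \qed

\medskip
We turn to Theorem~\ref{T.blowup}. We shall braid three real circles, using
twists which all stay away from a fixed neighbourhood of their
complexifications.

\begin{ccote}\label{spheres}
{\it Construction of $\widetilde M$.}
Let $(M',\tau)$ be a small blow-up of $M$ at a real point, and let $L$ be its
real locus. In the exceptional $\bbc P^2$, choose a smooth real conic $S$ with
real points. It is an invariant symplectic sphere. The circle $K=S^\tau$ bounds
a disc in $\bbr P^2\subset L$, so it is an unknot in a ball of $L$.

Choose real Darboux coordinates $(z_1,z_2,z_3)$ centred at a point of $K$, in
which $S=\{z_1=z_2=0\}$. Extend the projection to the $z_3$-axis to an
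equivariant tubular neighbourhood of $S$. The normal bundle of $S$ has a nowhere
vanishing equivariant section $s$, equal to $(0,1)$ near the origin of the chart
and inducing the zero framing of $K$. Indeed, one can first choose $s$ near $K$.
It extends over one hemisphere of $S$ because $\bbc^2-\{0\}$ is simply
connected, and over the other by symmetry.

For small $\delta>0$, the graphs of $-\delta s$, $0$ and $\delta s$ are disjoint
invariant symplectic spheres $S_{-1}$, $S_0$, $S_1$. Their real circles form the
closure of the trivial $3$-braid in a ball of $L$. Near the origin,
$S_j=\{z_1=0,\ z_2=j\delta\}$.

Where $z_3\neq0$, let $\theta_3$ be its angle, and put
$$
\zeta=(z_1e^{-2\pi i\theta_3},\,z_2)\,,\qquad q=\pi(|z_1|^2+|z_3|^2)\,.
$$
As in \ref{constr}, the symplectic form is the sum of the standard form in
$\zeta$ and of $d\theta_3\wedge dq$. The real structure is
$(\zeta,q,\theta_3)\mapsto(\bar\zeta,q,-\theta_3)$. Fix a small $r>0$, and then
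take $\delta$ with $4\pi\delta^2<r$. These coordinates identify an open subset
$V$ of the chart with
$$
\{|\zeta|<2\delta\}\times(r,2r)\times\bbr/\bbz\,,
$$
and $S_j\cap V=\{\zeta=(0,j\delta)\}$. Let $\zeta_\pm=(0,\pm\delta/2)$. For an
open interval $J\subset(r,2r)$, put
$$
U_\pm(J)=\big\{\tfrac34\delta<|\zeta-\zeta_\pm|<\tfrac54\delta,\ \ q\in J\big\}
\subset V\,.
$$
There is a neighbourhood of $S_{-1}\cup S_0\cup S_1$ which is disjoint from all
these sets. Let $\widetilde M$ be a blow-up of $M'$ along the three spheres,
performed inside this neighbourhood. Any real structure on $M'$ which agrees
with $\tau$ outside the sets $U_\pm(J)$ induces a real structure on this one
symplectic manifold.
\end{ccote}

\begin{ccote}\label{braid}
{\it The effect of one twist.}
On $U_\pm(J)$, let $T$ act with moment map $\Phi=(\pi|\zeta-\zeta_\pm|^2,q)$,
and let $G=SU(2)$ act linearly on $\zeta-\zeta_\pm$. Let $\rho$ be the subgroup
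$SO(2)$. Then $U_\pm(J)$ is a twisting region. As $SU(2)$ is simply connected,
there are compactly supported $w$-twists for all $w$.

The set $L\cap V$ consists of two cylinders, one where $z_3>0$ and one where
$z_3<0$. Each has coordinates $(\zeta,q)$, with $\zeta$ in a real disc, and
contains the three vertical strands $\zeta=(0,j\delta)$. In each cylinder, the
surgery curve is a horizontal circle centred at $\zeta_\pm$. It bounds a
horizontal disc which meets exactly two adjacent strands. Its framing is
obtained by varying $q$, so it is the zero framing. Surgery with coefficient
$-1/w$ on such a curve gives back the cylinder, relative to its boundary, with
$|w|$ full twists inserted in these two strands \cite[\S9.H]{Ro}. Their
handedness is given by the sign of $w$.

The two cylinders are exchanged by the rotation
$(z_1,z_2,z_3)\mapsto(-z_1,z_2,-z_3)$ of $\bbr^3$. This rotation preserves
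$\zeta$, $q$ and the orientation, and it reverses each of the three real lines.
So the twists inserted in the two cylinders have the same handedness and
involve the same strands.
\end{ccote}

\begin{ccote}\label{volume}
{\it Real loci of large simplicial volume.}
Let $k\geq2$, and choose disjoint intervals $J_1<\dots<J_{2k}$ in $(r,2r)$.
Perform a compactly supported $1$-twist in $U_-(J_i)$ for each odd $i$, and a
compactly supported $(-1)$-twist in $U_+(J_i)$ for each even $i$. The supports
are disjoint, so we obtain a real structure on $M'$. By \ref{braid}, its real
locus is again diffeomorphic to $L$. The three real circles now form a link
$\Lambda_k$ in a ball which, up to mirror image, is the closure of the braid
$$
(\sigma_2^{-2}\sigma_1^{2})^k\,(\sigma_1^{2}\sigma_2^{-2})^k\,.
$$
The standard diagram of this link is connected, reduced, prime and alternating,
and it has $4k-2$ twist regions. By Menasco's theorem \cite{Me}, $\Lambda_k$ is
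hyperbolic. Lackenby proved that a hyperbolic link with a prime alternating
diagram having $t$ twist regions has volume at least $v_3(t-2)/2$, where $v_3$
is the volume of a regular ideal tetrahedron \cite[Theorem~1]{La}. Thus
${\rm vol}(S^3-\Lambda_k)\geq(2k-2)\,v_3$.

Let $W_k$ be the real blow-up of $S^3$ along $\Lambda_k$. It is a connected
summand of a component of the corresponding real locus in $\widetilde M$. The
orientation cover of $W_k$ consists of two copies of the exterior of
$\Lambda_k$, glued along their boundary tori. In dimension $3$, simplicial
volume is additive under connected sums and under gluing along incompressible
tori, and it equals ${\rm vol}/v_3$ for hyperbolic pieces \cite{Gr,So}. It is
also multiplicative under finite coverings. Hence the real locus has simplicial
volume at least $2k-2$.
\end{ccote}

\noindent As $\widetilde M$ does not depend on $k$, Theorem~\ref{T.blowup}
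follows. \qed

\medskip
It remains to prove Theorem~\ref{T.alg}. Circle bundles are known to occur as
real loci of projectivized vector bundles over surfaces; see \cite{Ko}. We must
find such examples among the degenerations of the trivial bundle. We use a
monad of a classical type, attributed to Peskine; compare \cite{St}. Its
special fibre will be defined over $\bbr$, although the family is not.

\begin{ccote}\label{monad}
{\it A degeneration of the trivial bundle.}
Let $S\subset\bbc P^3$ be a smooth real quadric whose real locus $\Sigma$ is a
torus (for $N=N(4k)$) or a sphere (for $N=L(4k,1)$). Let $d$ be a positive even
integer with $d^2\geq k$, and let $A=\calo_S(d)$. Choose two real planes whose
common line meets $\Sigma$ transversally in two points, and take $d$ generic
small real perturbations of each. The products of their equations are real
sections $g$ and $h$ of $A$. They vanish together, transversally, on a set $Z$
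of $2d^2$ points, all real.

Let $\cali$ be the ideal sheaf of $Z$. We have $H^1(S,A)=H^2(S,\calo)=0$, so the
Koszul sequence
$$
0\to\calo\to A\oplus A\to\cali\otimes A^2\to0
$$
shows that $H^1(S,\cali\otimes A^2)=0$. Hence there is a section $f$ of $A^2$
with any prescribed values on $Z$. We require each value to be non-zero, and
either real or purely imaginary. Put $\epsilon_z=1$ in the first case and
$\epsilon_z=-1$ in the second; these signs are at our disposal.

For $t\in\bbc$, consider the complex
$$
A^{-1}\xrightarrow{\ \alpha_t\ }A\oplus A^{-1}\oplus\calo\oplus\calo
\xrightarrow{\ \gamma_t\ }A\,,
$$
where
$$
\alpha_t=(f,t,g,h)\,,\qquad \gamma_t(u,v,x,y)=fv-tu+gy-hx\,.
$$
The sections $f$, $g$, $h$ have no common zero. Therefore the sheaves
$E_t=\ker\gamma_t/{\rm im}\,\alpha_t$ form a vector bundle of rank $2$ over
$S\times\bbc$. For $t\neq0$, each class has a unique representative with $v=0$,
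and then $u$ is determined by $(x,y)$. Thus $E_t\approx\calo\oplus\calo$. The
projective bundles $X_t={\mathbb P}(E_t)$ form a smooth projective family with
$X_t\approx(\bbc P^1)^3$ for $t\neq0$.
\end{ccote}

\begin{ccote}\label{realE}
{\it The bundle $E_0$ is defined over $\bbr$.}
The maps $u\mapsto(u,0,0,0)$ and $(u,v,x,y)\mapsto v$ induce a sequence
\begin{equation}\label{E.ext}
0\to A\to E_0\to\cali\otimes A^{-1}\to0\,,
\end{equation}
which is clearly exact outside $Z$. Near a point $z\in Z$, trivialize $A$ by a
real section. As $f$ is invertible there, each class in $E_0$ has a unique
representative with $u=0$, and $(x',y')=(-fx,-fy)$ are fibre coordinates. In
these coordinates, \eqref{E.ext} becomes
\begin{equation}\label{E.local}
1\longmapsto(g,h)\,,\qquad (x',y')\longmapsto f^{-2}(gy'-hx')\,.
\end{equation}
So \eqref{E.ext} is exact everywhere.

The stalk at $z$ of ${\mathcal E}xt^1(\cali,\calo)$ is the residue field, and it
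is generated by the Koszul extension, which is real. By \eqref{E.local}, the
local class of \eqref{E.ext} is $f(z)^2$ times this generator, so it is real as
well. Since ${\mathcal H}om(\cali\otimes A^{-1},A)=A^2$ and $H^1(S,A^2)=0$, an
element of ${\rm Ext}^1(\cali\otimes A^{-1},A)$ is determined by its local
classes. The class of \eqref{E.ext} is therefore invariant under complex
conjugation, and \eqref{E.ext} is the complexification of an extension defined
over $\bbr$. This provides an anti-holomorphic involution of $X_0$. Its fixed
set is the projectivization of a real plane bundle $V\to\Sigma$.
\end{ccote}

\begin{ccote}\label{eulerV}
{\it The Euler number of $V$.}
Outside $Z$, the sequence \eqref{E.ext} gives a real trivialization of
$\det E_0$. By \eqref{E.local}, it extends over $z\in Z$, where its value is
$f(z)^{-2}\,dx'\wedge dy'$. It therefore orients $V$. Over the real local ring
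at $z$, our extension is isomorphic to the one given by \eqref{E.local} with
$f^{-2}$ replaced by the real constant $f(z)^{-2}$, since both have the same
class. In the resulting real coordinates, the orientation of $V$ is
$\epsilon_z\,dx'\wedge dy'$.

As $d$ is even, the real line bundle defined by $A$ over $\Sigma$ has a nowhere
vanishing section. Its image in $V$ vanishes exactly on $Z$. Near $z$, it is
$(g,h)$ multiplied by a nowhere vanishing function. Hence, for an orientation
of $\Sigma$,
$$
e(V)=\sum_{z\in Z}\epsilon_z\,{\rm sign}\big((dg\wedge dh)_z\big)\,.
$$
This is a sum of $2d^2\geq2k$ signs which can be chosen freely, so we may
arrange that $e(V)=2k$. The projectivization of $V$ is then the oriented circle
bundle over $\Sigma$ with Euler number $4k$, which is $N$.
\end{ccote}

\noindent This proves the first part of Theorem~\ref{T.alg}. For the second,
take the product with $(\bbc P^1)^{n-3}$. The torsion subgroup of the first
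homology of the real locus has order $4k$, and a real deformation does not
change the diffeomorphism type of the real locus. \qed

\section{Remarks}\label{S.remarks}

\begin{ccote}
The symplectic theorems do not follow from Theorem~\ref{T.alg}. The bundles
$E_0$ become more unstable as $d$ grows, so the K\"ahler class of $X_0$ has to
vary. In Theorems~\ref{T.main}, \ref{T.product} and~\ref{T.blowup}, one
symplectic form serves for all the real structures, because
Lemma~\ref{L.gauge} imposes no bound on $dh$.
\end{ccote}

\begin{ccote}
The factor $4$ in Theorem~\ref{T.main} is the one predicted by the theory of
conjugation spaces. The ring $H^*(N(e);\bbz_2)$ has dimension $8$ exactly when
$e$ is even, and all its classes of degree $1$ then have square zero exactly
when $4$ divides $e$. So, for $b>c$, the ring isomorphism $\kappa$ is the only
obstruction to realizing $N(e)$ as a compatible real locus of $M_{a,b,c}$.
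\end{ccote}

\begin{ccote}
We do not settle two stronger forms of the problem. The first is whether a
single projective variety can have infinitely many real loci up to
homeomorphism; in Theorem~\ref{T.alg}, the variety $X_0$ depends on $k$. The
second is whether (F2) can fail for a monotone symplectic manifold. For the
monotone manifold $M_{1,1,1}$, Theorem~\ref{T.main} rules this out only among
the real structures compatible with $T$.
\end{ccote}

\end{document}
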